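\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{LEMMA}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\op}{{\rm op}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title{Asymmetric Covariance Estimates for Matrix Functions and\\
Strong Convergence of Log-concave Matrix Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Haagerup and Thorbj\o rnsen, polynomials in independent GUE matrices have no outlying eigenvalues. Guionnet and Shlyakhtenko extended this to interacting matrices whose potential is convex in an operator sense. We show that ordinary convexity suffices, and that it need not be strict: every unitarily invariant log-concave ensemble of $d$ Hermitian matrices that converges in distribution converges strongly. In particular, every multi-matrix model with a uniformly convex polynomial potential converges strongly, however large the coupling. The proof rests on an $L^p$--$L^q$ covariance estimate, resembling one of Carlen, Cordero-Erausquin and Lieb, for equivariant functions of Gaussian matrices.
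\end{abstract}

\medskip
\leftline{\footnotesize\qquad Mathematics subject classification: 60B20, 46L54, 26D10}
\leftline{\footnotesize\qquad Key Words: log-concavity, matrix models, strong convergence, covariance estimates}

\section{Introduction}

Let $\HH_N$ be the space of Hermitian $N\times N$ matrices, and let $\tr=N^{-1}\Tr$. We give $\HH_N^d$ the Hilbert--Schmidt norm $|X|=(\sum_i\Tr X_i^2)^{1/2}$. An \emph{ensemble} is a random element $X=(X_1,\dots,X_d)$ of $\HH_N^d$. It is \emph{invariant} if $UXU^*=(UX_1U^*,\dots,UX_dU^*)$ has the same law as $X$ for every unitary $U$. It is \emph{log-concave} if it has a log-concave density on the affine hull of its support.

The standard invariant ensemble is the multi-matrix model
\begin{equation}\label{model}
\dd\mu_N={\rm const}\cdot e^{-N\Tr V(X)}\dd X\ ,
\end{equation}
where $V$ is a self-adjoint polynomial in $d$ non-commuting variables. It is log-concave when $\Tr V$ is convex. Another example is the uniform measure on an invariant convex body, such as $\{\sum_iX_i^2\le 1\}$.

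A sequence of ensembles $X^N$ \emph{converges in distribution} if, for every non-commutative polynomial $P$, $\tr P(X^N)$ converges in probability to a constant $\tau(P)$. It \emph{converges strongly} if, in addition, for every $P$,
\begin{equation}\label{strong}
\|P(X^N)\|_\op\ \longrightarrow\ \|P\|_\tau:=\lim_{k\to\infty}\tau\big((P^*P)^k\big)^{1/2k}<\infty
\end{equation}
in probability. The first notion ignores any $o(N)$ eigenvalues. The second says that no eigenvalue of a self-adjoint $P(X^N)$ stays away from the support of the limiting spectral measure.

Haagerup and Thorbj\o rnsen \cite{HT} proved (\ref{strong}) for independent GUE matrices, and Collins and Male \cite{CM} proved it for independent invariant matrices that individually have no outliers. The more recent methods of \cite{BBH,CGTH} also rely on Gaussian structure, independence or exact moment formulas.

For interacting matrices, the basic result is due to Guionnet and Shlyakhtenko \cite{GS}. They assume, globally or on a suitable ball, the \emph{operator} inequality
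\begin{equation}\label{opconv}
\sum_i\big\{\mathcal D_iV(X)-\mathcal D_iV(X'),\,X_i-X_i'\big\}\ \ge\ \kappa\sum_i(X_i-X_i')^2\ ,\qquad\kappa>0\ ,
\end{equation}
where $\mathcal D_i$ is the cyclic derivative and $\{\cdot,\cdot\}$ is the anticommutator. Under (\ref{opconv}), the Langevin dynamics contracts in operator norm. Jekel, Nikitopoulos and Parraud \cite{JNP} obtain strong convergence, from an expansion in $1/N^2$, for smooth convex potentials that obey further bounds on the second derivative.

Uniform convexity of $\Tr V$ is only the trace of (\ref{opconv}). It is known to keep the norms $\|X_i^N\|_\op$ bounded \cite{GMS}, and to give convergence in distribution for large classes of potentials \cite{Je}. As far as we know, it has remained open whether it excludes outliers. Our first theorem shows that it does, and that log-concavity is all that matters.

\begin{thm}[Strong convergence]\label{main}
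Fix $d$, and let $X^N$ be invariant log-concave ensembles in $\HH_N^d$, with $N\to\infty$ along any sequence. If $X^N$ converges in distribution, then it converges strongly.
\end{thm}

When $\Tr V$ is uniformly convex, the hypothesis of convergence in distribution holds for (\ref{model}), and so the conclusion is unconditional; see Theorem~\ref{convex}.

Theorem~\ref{main} comes from a statement at fixed $N$. We call a matrix valued map $Y$ \emph{equivariant} if $Y(UXU^*)=UY(X)U^*$ for every unitary $U$. The letters $C,c$ denote positive universal constants, and a subscript indicates dependence on a parameter.

\begin{thm}[Few eigenvalues means none]\label{none}
There is a universal $\theta>0$, and for each $d$ there is $\delta_d>0$, with the following property. Let $X$ be an invariant log-concave ensemble in $\HH_N^d$ whose covariance operator is at most $\sigma^2/N$. Let $Y:\HH_N^d\to\HH_N$ be equivariant and $K$-Lipschitz. Suppose that $\Omega\subset\R$ is open and that
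$$\E\tr 1_\Omega(Y(X))\le\delta\ ,\qquad\text{where}\quad N^{-2}\le\delta\le\delta_d\ .$$
Then for all $t\geq0$, the eigenvalues $\lambda_i$ of $Y(X)$ satisfy
\begin{equation}\label{noneq}
\PP\Big(\max_i\dist(\lambda_i,\R\setminus\Omega)>K\sigma\,(C_d\,\delta^\theta+t)\Big)\le Ce^{-ct\sqrt N}\ .
\end{equation}
\end{thm}

The estimate behind Theorem~\ref{none} resembles one of Carlen, Cordero-Erausquin and Lieb \cite{CCL}. To bound a covariance, they run the diffusion semigroup on one factor and estimate the result in $L^p$, $p>2$, by applying the generator to the $p$-th power of a norm. The other factor then enters only through an $L^q$ norm with $q<2$. This asymmetry is what is needed here, since a projection of small rank is much smaller in $L^q$ than in $L^2$.

Let $G=(G_1,\dots,G_D)$ be independent GUE matrices. Thus $G=N^{-1/2}\sum_\alpha\zeta_\alpha e_\alpha$, where $(e_\alpha)$ is an orthonormal basis of $\HH_N^D$ and the $\zeta_\alpha$ are independent standard Gaussians. For a matrix valued function $g$ of $G$, and with $\partial_\alpha=\partial/\partial\zeta_\alpha$, put
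$$\|g\|_p^p=\E\tr (g^*g)^{p/2}\ ,\qquad \|g\|_{4,2}^4=\E(\tr g^*g)^2\ ,\qquad \|\nabla g\|_2^2=\sum_\alpha\|\partial_\alpha g\|_2^2\ .$$

\begin{thm}[Asymmetric covariance estimate]\label{asym}
There are universal exponents $q<2<p$, with $1/p+1/q=1$, such that for all $N$ and $D$, all equivariant $g:\HH_N^D\to\HH_N$, and all $h:\HH_N^D\to\HH_N$,
\begin{equation}\label{asymeq}
|\E\tr(gh)|\le C\big(\|g\|_{4,2}+\|\nabla g\|_2\big)\,\|h\|_q\ .
\end{equation}
\end{thm}

For centered $g$, the left side is the covariance of $g$ and $h$. Note that the first factor on the right involves only Hilbert--Schmidt norms of matrices.

\begin{remark}
Our values of $p-2$ and $\theta$ are very small. We show in Section 4 that $p\le3$ is necessary, but we do not know the best exponent. We also do not prove convergence in distribution for general log-concave ensembles, which is why it is a hypothesis in Theorem~\ref{main}.
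\end{remark}

Theorem~\ref{asym} is proved in Section 2, except for a lemma on polynomials that is left to the appendix, Section 6. Theorems~\ref{none} and \ref{main} are proved in Section 3. Section 4 has examples that show the role of each hypothesis, and Section 5 treats the model (\ref{model}).

\section{Bounds on Covariance}

Let $L=\sum_\alpha(\partial_\alpha^2-\zeta_\alpha\partial_\alpha)$. Let $\Pi_k$ be the projection onto the Hermite polynomials of degree $k$, on which $L=-k$, and put $T_z=\sum_kz^k\Pi_k$. Thus $e^{tL}=T_{e^{-t}}$. Conjugation by a unitary matrix is an orthogonal transformation of $\zeta$, so each $\Pi_k$ preserves equivariance.

We shall use the semigroup to replace $g$ by a polynomial, to which the following lemma applies. This lemma is the only step in which equivariance is exploited.

\begin{lem}\label{poly}
There is a universal $b\geq1$ such that, for all $N,D,n\ge1$, every equivariant polynomial $W:\HH_N^D\to\HH_N$ of degree at most $n$ satisfies
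\begin{equation}\label{polyeq}
\|W\|_4\le Cn^b\,\|W\|_{4,2}\ .
\end{equation}
\end{lem}

The two sides of (\ref{polyeq}) have the same exponent with respect to the probability measure. This is essential: for scalar polynomials, the ratio of the $L^4$ and $L^2$ norms can be exponential in $n$. Consequently, we need an approximating polynomial that is controlled in $L^4$, which the orthogonal projection does not provide.

\medskip
\noindent{\bf Proof of Theorem~\ref{asym}:} Let $F$ be a polynomial in $\zeta$ with values in a complex Hilbert space, and let $F_s=\exp(se^{i\varphi}L)F$ for $s\ge0$. As in \cite{CCL}, we test the equation against a power of the norm. Write $\langle F_s,\partial_\alpha F_s\rangle=x_\alpha+iy_\alpha$. Integrating by parts, and using $x_\alpha^2+y_\alpha^2\le|F_s|^2|\partial_\alpha F_s|^2$, we find for $|\varphi|\le\pi/3$ that
\begin{align}
\frac{\rm d}{{\rm d}s}\E|F_s|^4
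&=-4\sum_\alpha\E\re\Big[e^{i\varphi}\big(|F_s|^2|\partial_\alpha F_s|^2+2x_\alpha(x_\alpha+iy_\alpha)\big)\Big]\nonumber\\
&\le-4\sum_\alpha\E\big[(3x_\alpha^2+y_\alpha^2)\cos\varphi-2x_\alpha y_\alpha\sin\varphi\big]\ \le\ 0\ .\label{sector}
\end{align}
Therefore $\|T_zF\|_{4,2}\le\|F\|_{4,2}$ for matrix valued polynomials $F$, whenever $z=e^{-t}$ with $|\im t|\le\sqrt3\,\re t$.

This applies to
$$z(\omega)=\omega\, e^{-7\sqrt{1-\omega}}\ ,\qquad 0<|\omega|<1\ .$$
Indeed, $v=\sqrt{1-\omega}$ satisfies $|\im v|\le\re v$. Moreover $|\arg\omega|\le\pi|v|$: if $|\arg\omega|\ge\pi/2$ then $|v|\ge1$, and otherwise $|v|^2\ge\sin|\arg\omega|\ge2|\arg\omega|/\pi$. Thus $t=-\log\omega+7v$ satisfies
$$|\im t|\le(\pi\sqrt2+7)\re v\le7\sqrt3\,\re v\le\sqrt3\,\re t\ .$$

Since $z(0)=0$ and $|z(\omega)|<1$, we have $z(\omega)^k=\sum_{j\ge k}b_{jk}\omega^j$, with real coefficients $|b_{jk}|\le1$. Hence
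$$T_{z(\omega)}g=\sum_{j\ge0}\omega^jg_j\ ,\qquad\text{where}\quad g_j=\sum_{k\le j}b_{jk}\Pi_kg\ .$$
Each $g_j$ is a Hermitian equivariant polynomial of degree at most $j$, and
\begin{equation}\label{cauchy}
\|g_j\|_2\le\|g\|_2\ ,\qquad\|g_j\|_{4,2}\le\|g\|_{4,2}\ .
\end{equation}
The first bound holds by orthogonality. The second is Cauchy's estimate when $g$ is a polynomial, equivariant or not. It extends to all $g$ by density, since $\Pi_k$ is bounded on $L^4$.

Now normalize so that $\|g\|_{4,2}+\|\nabla g\|_2=1$. Given $n\ge1$, take $\omega=1-n^{-1/2}$ and $A=\sum_{j\le n}\omega^jg_j$. Then $z=z(\omega)$ lies in $[0,1)$ and $1-z\le8n^{-1/4}$. Since $(1-z^k)^2\le k(1-z)$, we get
$$\|g-T_zg\|_2^2\le8n^{-1/4}\sum_kk\|\Pi_kg\|_2^2=8n^{-1/4}\|\nabla g\|_2^2\ .$$
By (\ref{cauchy}), $\|T_zg-A\|_2\le\sqrt n\,e^{-\sqrt n}$ and $\|A\|_{4,2}\le n+1$. With $\beta=b+1$, Lemma~\ref{poly} now yields
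\begin{equation}\label{split}
\|A\|_4\le Cn^\beta\ ,\qquad\|g-A\|_2\le Cn^{-1/8}\ .
\end{equation}

By the min-max principle, the number of eigenvalues of $g$ of modulus greater than $2\lambda$ is at most the number of eigenvalues of $A$ of modulus greater than $\lambda$, plus the corresponding number for $g-A$. For $\lambda\ge1$, choose $n=\lceil\lambda^{1/(4\beta)}\rceil$. Then (\ref{split}) and Chebyshev's inequality give
$$\E\tr1_{\R\setminus[-2\lambda,2\lambda]}(g)\le C\big(n^{4\beta}\lambda^{-4}+n^{-1/4}\lambda^{-2}\big)\le C\lambda^{-2-1/(16\beta)}\ .$$
Thus $\|g\|_p\le C$ for $p=2+1/(32\beta)$, and (\ref{asymeq}) follows from H\"older's inequality. \qed

\begin{remark}
The sector in (\ref{sector}) is classical \cite{LP}. The use of complex time and conformal maps to separate low from high degrees comes from Mendel and Naor \cite{MN} and from Eskenazis and Ivanisvili \cite{EI1}. For polynomials in free semicircular variables, the analog of (\ref{polyeq}) follows from Bo\.zejko's version of Haagerup's inequality, and Biane \cite{Bi} showed that the free Ornstein--Uhlenbeck semigroup is ultracontractive. Theorem~\ref{asym} is a form of this phenomenon that holds at finite $N$, for arbitrary equivariant functions.
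\end{remark}

\section{Bounds on Outliers}

We use two results on log-concave measures. The first is the Kannan--Lov\'asz--Simonovits conjecture, now a theorem \cite[Theorem 1.1]{BKL}; see also \cite{BK}. It says that the Poincar\'e constant of a log-concave random vector $X$ is at most $C\|{\rm Cov}X\|_\op$. By \cite{GM}, it follows that for every 1-Lipschitz function $\psi$,
\begin{equation}\label{kls}
\PP\big(|\psi(X)-{\rm median}\,\psi(X)|>t\,\|{\rm Cov}X\|_\op^{1/2}\big)\le Ce^{-ct}\ .
\end{equation}

The second concerns Eldan's stochastic localization \cite{El}. Let $Z$ be a compactly supported log-concave vector in a Euclidean space $E$ of dimension $m$, and suppose that $Z$ is isotropic (centered, with identity covariance). Tilt its law by the weight $e^{y\cdot x-t|x|^2/2}$. Let $a(t,y)$ be the mean of the tilted law, so that $\nabla_ya(t,y)$ is its covariance. For a standard Brownian motion $B$ in $E$, solve
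\begin{equation}\label{loc}
y_t=B_t+\int_0^ta(s,y_s)\dd s\ .
\end{equation}
It is well known that $y_t$ has the law of $tZ+B_t$, with $Z$ independent of $B$. Let $\ell_1(t)\ge\dots\ge\ell_m(t)\geq0$ be the eigenvalues of $A_t=\nabla_ya(t,y_t)$. The Brascamp--Lieb inequality \cite{BL} gives $\ell_1(t)\le1/t$. Klartag and Lehec \cite{KL}, building on work of Guan, proved that for some universal $\alpha>0$, the times $t_k=\inf\{t:\ell_k(t)\ge3\}$ satisfy
\begin{equation}\label{KLeq}
\PP(t_k\le t)\le C\,\frac mk\,\exp(-t^{-\alpha})\qquad\text{for all }t>0\text{ and }1\le k\le m\ .
\end{equation}

We use (\ref{loc}) to write $Z$, approximately, as a function of Gaussian noise. This is the Brownian transport map of \cite{MS}, and the estimate of its derivative below follows \cite{KL}.

\begin{lem}\label{transport}
Let $S\ge1$. The map $B\mapsto y_S/S$ commutes with every orthogonal transformation of $E$ that preserves the law of $Z$. Its Malliavin matrix $\Gamma$ satisfies $\E\Tr\Gamma^r\le C_r\,m$ for every $r\ge1$.
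\end{lem}

\noindent{\bf Proof:} The function $a$ is smooth, with bounded derivatives in $y$. Hence the solution of (\ref{loc}) is unique, which gives the first assertion, and it is a differentiable Lipschitz function of the path $B$. Differentiating (\ref{loc}) gives
$$\Gamma=S^{-2}\int_0^SM_{S,s}M_{S,s}^*\dd s\ ,\qquad\text{where}\quad\partial_tM_{t,s}=A_tM_{t,s}\ ,\quad M_{s,s}=1\ .$$
Apply Gronwall's inequality on the $k$-th exterior power of $E$. It shows that the product of the $k$ largest singular values of $M_{S,s}$ is at most $\exp\int_s^S(\ell_1+\dots+\ell_k)\dd t$. By Weyl's majorization theorem,
$$\Tr(M_{S,s}M_{S,s}^*)^r\le\sum_k\exp\Big(2r\int_s^S\ell_k(t)\dd t\Big)\ .$$
The integral on the right is at most $\log(S/s)$, and it is also at most $3+\log(S/(t_k\wedge1))$. Use the first bound for $s\geq1$ and the second for $s<1$. The triangle inequality for the Schatten norm then gives $\Tr\Gamma^r\le C_r\sum_k(t_k\wedge1)^{-2r}$. Finally, (\ref{KLeq}) and $\min(1,x)\le\sqrt x$ give
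$$\sum_k\PP(t_k\le t)\le Cm\exp(-t^{-\alpha}/2)\ ,$$
and we integrate this against $t^{-2r-1}\dd t$ on $(0,1)$. \qed

\medskip
\noindent{\bf Proof of Theorem~\ref{none}:} Rescale $Y$ so that $K\sigma=1$, and define $\theta>0$ by $1/q=1/2+2\theta$. For open $\Omega$, put
$$\nu(\Omega)=\E\tr1_\Omega(Y(X))\ ,\qquad\Omega_s=\{\lambda:\dist(\lambda,\R\setminus\Omega)>s\}\ .$$
The main step is to prove that, for every open $\Omega$ and every $0<s\le1$,
\begin{equation}\label{step}
s\,\nu(\Omega_s)\le C_d'\,\epsilon^{1+\theta}\ ,\qquad\text{where}\quad\epsilon=\max\{\nu(\Omega),N^{-2}\}\ .
\end{equation}

Both sides of (\ref{step}) are continuous in the law of $X$ for the total variation distance. Conditioning on a large ball, and at worst doubling $\sigma^2$, we may therefore suppose that $X$ is bounded. Let $\Sigma$ be its covariance operator, which commutes with unitary conjugation, and let $E$ be the range of $\Sigma$. Then $Z=\Sigma^{-1/2}(X-\E X)$ is invariant and is isotropic in $E$, and $m\le dN^2$. Drive (\ref{loc}) by the projection onto $E$ of a standard Brownian motion in $\HH_N^d$. As $S\to\infty$, the ensemble
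$$X_S=\E X+\Sigma^{1/2}y_S/S$$
converges to $X$ in total variation, so it suffices to prove (\ref{step}) for $X_S$. This ensemble is log-concave, has covariance at most $2\Sigma$, and is an equivariant function of the Brownian path.

Theorem~\ref{asym} applies to bounded equivariant functions $g$ of this path, with $\nabla$ the Malliavin derivative. To see this, condition on the increments over a dyadic partition of $[0,S]$, which are multiples of independent GUE matrices. Conditioning preserves equivariance and does not increase $\|g\|_{4,2}$, $\|\nabla g\|_2$ or $\|h\|_q$. Since (\ref{asymeq}) is uniform in $D$, we may then refine the partition.

Choose a smooth $\phi:\R\to[0,s]$ with $|\phi'|\le2$, equal to $s$ on $\Omega_s$ and supported in $\Omega$. We take
$$g=\phi(Y(X_S))\qquad\text{and}\qquad h=1_\Omega(Y(X_S))\ ,$$
so that
\begin{equation}\label{gh}
\E\tr(gh)\ge s\,\nu(\Omega_s)\qquad\text{and}\qquad\|h\|_q\le\epsilon^{1/2+2\theta}\ .
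\end{equation}

In an eigenbasis of a matrix $H$, the derivative of $H\mapsto\phi(H)$ is entrywise multiplication by the divided differences
$$\frac{\phi(\lambda_i)-\phi(\lambda_j)}{\lambda_i-\lambda_j}\ ,$$
read as $\phi'(\lambda_i)$ when $\lambda_i=\lambda_j$. These are bounded by $2$, and they vanish unless $\lambda_i$ or $\lambda_j$ lies in $\Omega$. Thus the derivative has norm at most $2$ and rank at most $2kN$, where $k$ is the number of eigenvalues in $\Omega$.

It follows first that $(\tr g^2)^{1/2}$ is a $2KN^{-1/2}$-Lipschitz function of $X_S$. Its mean is at most $s\sqrt\epsilon$, and so (\ref{kls}) gives
\begin{equation}\label{g42}
\|g\|_{4,2}\le s\sqrt\epsilon+C/N\le C\sqrt\epsilon\ .
\end{equation}
Next, let $J$ be the derivative of $g$ as a function of $y_S/S$. It exists almost surely because $y_S$ has a density, and the chain rule applies \cite[Section 1.2]{Nu}. The norm of $J$ is at most $CN^{-1/2}$, and its rank is at most $2kN$, where $\E k\le N\epsilon$. Let $\gamma_1\ge\gamma_2\ge\cdots$ be the eigenvalues of $\Gamma$. H\"older's inequality and Lemma~\ref{transport}, with $r=1/(2\theta)$, give
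\begin{equation}\label{grad}
\begin{split}
\|\nabla g\|_2^2=\frac1N\,\E\Tr(J\Gamma J^*)&\le\frac C{N^2}\,\E\sum_{i\le2kN}\gamma_i\\
&\le\frac C{N^2}\,(2N^2\epsilon)^{1-2\theta}\,(CdN^2)^{2\theta}\le C_d\,\epsilon^{1-2\theta}\ .
\end{split}
\end{equation}
Inserting (\ref{gh}), (\ref{g42}) and (\ref{grad}) into (\ref{asymeq}) proves (\ref{step}).

We now iterate in the manner of De Giorgi. Choose $\delta_d\le1/4$ with $2C_d'\delta_d^\theta\le1$, and put
$$\epsilon_j=2^{-j}\delta\ ,\qquad s_0=0\ ,\qquad s_{j+1}=s_j+2C_d'\epsilon_j^\theta\ .$$
Suppose that $\nu(\Omega_{s_j})\le\epsilon_j$ and $\epsilon_j\ge N^{-2}$. Since $\Omega_{s+s'}\subset(\Omega_s)_{s'}$, inequality (\ref{step}) applied to $\Omega_{s_j}$ gives $\nu(\Omega_{s_{j+1}})\le\epsilon_{j+1}$. Hence $\nu(\Omega_{s_\infty})\le N^{-2}$, where $s_\infty=\lim s_j= C_d\,\delta^\theta$. The probability that some eigenvalue lies in $\Omega_{s_\infty}$ is therefore at most $1/N\le1/2$. In other words, $\max_i\dist(\lambda_i,\R\setminus\Omega)$ has a median that is at most $s_\infty$. This is a $K$-Lipschitz function of $X$, by Weyl's perturbation inequality, and so (\ref{kls}) yields (\ref{noneq}). \qed

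\medskip
\noindent{\bf Proof of Theorem~\ref{main}:} We drop the superscript $N$. The seminorm $(\tr X_i^2)^{1/2}$ converges in probability, so $\E\tr X_i^2$ is bounded, by Borell's lemma on seminorms of log-concave vectors. Let $m_i$ be the limit of $\tr X_i$, and put
$$\widetilde X_i=X_i-(\tr X_i-m_i)1\ .$$
Then $\widetilde X$ is invariant and log-concave, it converges in distribution to $\tau$, and $\|\widetilde X_i-X_i\|_\op\to0$ in probability. Thus it is enough to prove that $\widetilde X$ converges strongly.

Unitary conjugation acts irreducibly on the traceless Hermitian matrices. The covariance of $\widetilde X_i$ is therefore a scalar on this space, at most $N(N^2-1)^{-1}\E\tr X_i^2$, and it vanishes on the identity. So the covariance operator of $\widetilde X$ is at most $\sigma^2/N$, with $\sigma$ independent of $N$.

Apply Theorem~\ref{none} with $Y(\widetilde X)=\widetilde X_i$, $\delta=\delta_d$ and $\Omega=\{|\lambda|>R_0\}$. For large $R_0$, its hypothesis holds by Chebyshev's inequality. We obtain an $R$ such that $\max_i\|\widetilde X_i\|_\op\le R$ with probability tending to one.

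Fix $P$, and let $Q=P^*P$. With probability tending to one, the eigenvalues of $Q(\widetilde X)$ lie in a fixed compact interval. Their empirical measure thus converges weakly in probability to a compactly supported measure with moments $\tau(Q^k)$. The top of its support is $\|P\|_\tau^2$, which gives the lower bound in (\ref{strong}).

For the upper bound, let $\chi(x)=\max\{-R,\min\{x,R\}\}$, and put
$$Y(X)=Q\big(\chi(X_1),\dots,\chi(X_d)\big)\ .$$
This map is equivariant. It is Lipschitz with a constant independent of $N$, because $\chi$ acts as a contraction in the Hilbert--Schmidt norm and $\|\chi(X_i)\|_\op\le R$. Also, $Y(\widetilde X)=Q(\widetilde X)$ with probability tending to one. For $\eta>0$ and $\Omega=(\|P\|_\tau^2+\eta,\infty)$, we therefore have $\E\tr1_\Omega(Y(\widetilde X))\to0$. By Theorem~\ref{none}, $\|Q(\widetilde X)\|_\op\le\|P\|_\tau^2+2\eta$ with probability tending to one. \qed

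\begin{remark}
Suppose that the potential of $X$ has Hessian at least $N/\sigma^2$. By Caffarelli's theorem \cite{Ca}, the Brenier map from $d$ GUE matrices to $X$ is $\sigma$-Lipschitz, and it is equivariant by uniqueness. It can then replace Lemma~\ref{transport}, and Gaussian concentration can replace (\ref{kls}). Thus the uniformly convex case, and Theorem~\ref{convex} in particular, does not depend on \cite{BKL} or \cite{KL}.
\end{remark}

\section{Examples and Remarks on the Hypotheses}

In these examples $G$ is a single GUE matrix.

\medskip
{\bf (1.) Invariance cannot be dropped:} Fix a unit vector $v$, and let $X=G+3vv^*$. This ensemble is Gaussian and converges in distribution to the semicircle law on $[-2,2]$. However, $\|X\|_\op\ge\langle v,Xv\rangle\to3$.

\medskip
{\bf (2.) A Poincar\'e inequality cannot replace log-concavity:} In the previous example, let $v$ be uniform on the unit sphere and independent of $G$. Now $X$ is invariant. Being a Lipschitz image of $(G,v)$, it satisfies a Poincar\'e inequality with constant $O(1/N)$. The outlier is still there. So Theorem~\ref{none} is not a consequence of invariance and concentration alone.

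\medskip
{\bf (3.) The exponent $p$ is at most $3$:} Take $g=\phi((2-G)/\varepsilon)$, where $\phi$ is smooth and compactly supported, with $\phi(0)=1$. In the limit $N\to\infty$, both $\|g\|_p^p$ and $\|g\|_{4,2}^2$ are of order $\varepsilon^{3/2}$. The quantity $\|\nabla g\|_2^2$ tends to the double integral of the squared divided difference against the semicircle law, which is $O(\varepsilon)$. By duality, (\ref{asymeq}) requires $\varepsilon^{3/(2p)}\le C\varepsilon^{1/2}$, that is, $p\le3$.

\medskip
{\bf (4.) Convexity is weaker than (\ref{opconv}):} For $V(x)=x^4$, the function $\Tr V$ is convex, but the left side of (\ref{opconv}) need not even be positive. Let $E_{ij}$ be the $4\times4$ matrix with ones at $(i,j)$ and $(j,i)$ and zeros elsewhere. Take $X=E_{12}+2E_{24}$, $H=E_{13}-2E_{34}$ and $X'=X-\varepsilon H$. The $(1,1)$ entry of the left side of (\ref{opconv}) is then $-24\varepsilon^2+O(\varepsilon^3)$.

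\section{Application to Convex Matrix Models}

\begin{thm}[Convex matrix models]\label{convex}
Let $V$ be a self-adjoint polynomial. Suppose that for some $\kappa>0$ and all $N$, the function $\Tr V(X)-\kappa|X|^2/2$ is convex on $\HH_N^d$. Then the ensembles (\ref{model}) converge strongly.
\end{thm}

For example, let $Q$ be any self-adjoint homogeneous quartic polynomial, such as $-[X_1,X_2]^2$, and take
$$V=\sum_iX_i^2+\lambda\Big(\Big(\sum_iX_i^2\Big)^2+\varepsilon Q\Big)\ .$$
In the direction $H$, the second derivative of $\Tr(\sum_iX_i^2)^2$ is at least $4\sum_{i,j}\Tr(X_i^2H_j^2)$. By the Schwarz inequality, that of $\Tr Q$ is bounded by a multiple of the same sum. So the theorem applies once $\varepsilon$ is small in terms of $Q$, for \emph{every} coupling $\lambda\ge0$.

\medskip
\noindent{\bf Proof of Theorem~\ref{convex}:} By Theorem~\ref{main}, we need only check convergence in distribution. We use the Langevin dynamics, as in \cite{GS,Je}. Constants here depend on $V$. Consider
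$$\dd X_t=(2/N)^{1/2}\dd B_t-\mathcal DV(X_t)\dd t\ ,$$
where $\mathcal DV$ is the gradient of $\Tr V$. Let $X_t$ be the stationary solution, which has law $\mu_N$, and let $X_t'$ be the solution started at $0$ with the same noise.

Integration by parts gives $\E\langle X_0,\mathcal DV(X_0)\rangle=dN$, and hence $\E|X_0|^2\le CN$ by convexity. The monotonicity of the gradient gives
\begin{equation}\label{contract}
|X_t-X_t'|\le e^{-\kappa t}|X_0|\ .
\end{equation}
It also shows that $X_t'$ is a $(\kappa N)^{-1/2}$-Lipschitz function of $B$ in the Cameron--Martin norm. By equivariance and (\ref{contract}), $\E X'_{t,i}$ is a bounded multiple of the identity. Apply Gaussian concentration to $\langle v,X'_{t,i}v\rangle$, for $v$ in a $1/4$-net of the unit sphere with at most $9^{2N}$ points. We obtain an $R$ such that
\begin{equation}\label{net}
\PP\big(\|X'_{t,i}\|_\op>R+s\big)\le e^{-cN(1+s^2)}\qquad\text{for all }s,t\ge0\ .
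\end{equation}
Letting $t\to\infty$, the same bound holds for $X_0$.

Let $\chi$ be the truncation at $\pm R$, applied to each matrix. Let $X_t''$ start at $0$ and solve the equation with $\mathcal DV\circ\chi$ in place of $\mathcal DV$. This drift is bounded and Lipschitz for the norm $N^{-1/2}|\cdot|$, uniformly in $N$. By Gronwall's inequality and (\ref{net}), $N^{-1/2}\E|X_t'-X_t''|\to0$ as $N\to\infty$, for each fixed $t$. In the same norm, $X_t''$ is approximated by its Euler scheme, uniformly in $N$.

The output of the Euler scheme is built from finitely many independent GUE matrices by sums, products and applications of $\chi$. It converges in distribution, by Voiculescu's theorem \cite{MSp}, the boundedness of GUE norms and the Weierstrass theorem. Now $X\mapsto\tr P(\chi(X))$ is Lipschitz for $N^{-1/2}|\cdot|$, and $\chi(X_t)=X_t$ with probability tending to one. Choose $t$ large in (\ref{contract}), and then a small Euler step. We see that for every $\eta>0$ there is a constant $c_\eta$ such that $\PP(|\tr P(X_t)-c_\eta|>\eta)\le\eta$ for all large $N$. Since $X_t$ has law $\mu_N$, this proves convergence in distribution. \qed

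\section{Appendix}

We prove Lemma~\ref{poly}. The plan is to compare both sides of (\ref{polyeq}) with a model in which the traces appearing in $W$ are replaced by Gaussian variables. That such traces are asymptotically Gaussian is classical \cite{MSp}. What we need is a comparison whose \emph{relative} error is polynomial in $n$.

\medskip
{\bf A bound on derivatives.} Let $F$ be a polynomial of degree at most $n$ in a standard Gaussian vector, with values in a Hilbert space. Let $|\nabla^jF|$ be the Hilbert--Schmidt norm of its $j$-th derivative. We need the following inequality of Bernstein--Markov type (compare \cite{EI2}):
\begin{equation}\label{BM}
\|\nabla^jF\|_{L^4}\le e\sqrt{j!}\;n^j\,\|F\|_{L^4}\ .
\end{equation}
For $\rho\in[-1,1]$ we have $T_\rho F(x)=\E F(\rho x+\sqrt{1-\rho^2}\,y)$ with $y$ standard Gaussian, so $T_\rho$ is a contraction on $L^4$. Also, $T_\rho F$ is a polynomial in $\rho$ of degree at most $n$. Put $\lambda=\sqrt{1+n^{-2}}$ and $\widetilde F=T_\lambda F$. Chebyshev's bound on the growth of a polynomial outside $[-1,1]$ gives
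$$\|\widetilde F\|_{L^4}\le(\lambda+1/n)^n\|F\|_{L^4}\le e\|F\|_{L^4}\ .$$
Now $F=T_\rho\widetilde F$ with $\rho=1/\lambda$, and $\rho/\sqrt{1-\rho^2}=n$. Apply the identity $\sum_j|\E\nabla^j\psi|^2/j!=\E|\psi|^2$ to $\psi(y)=\widetilde F(\rho x+\sqrt{1-\rho^2}\,y)$. It gives $|\nabla^jF|^2\le j!\,n^{2j}\,T_\rho(|\widetilde F|^2)$, and (\ref{BM}) follows.

\medskip
{\bf The model.} For a word $u$ in the letters $1,\dots,D$, let $|u|$ be its length, $u^*$ its reversal, and $G_u$ the corresponding product of matrices. By the first fundamental theorem of invariant theory \cite{Pr}, a homogeneous equivariant polynomial is a linear combination of terms $\Tr G_{u_1}\cdots\Tr G_{u_m}\,G_w$ of the same degree. Let colons denote Wick ordering, taken entry by entry. Subtracting the Wick ordering of the top degree part and inducting on the degree, we can write
\begin{equation}\label{expand}
W=\sum_m\frac1{m!}\sum_{u_1,\dots,u_m,w}a_m(u_1,\dots,u_m;w)\;{:}\Tr G_{u_1}\cdots\Tr G_{u_m}\,G_w{:}\ .
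\end{equation}
Here the $u_i$ are not empty, and the total length of the words is at most $n$. By averaging, we may suppose that $a_m$ is symmetric in the $u_i$ and invariant under cyclic rotation of each $u_i$. Since $W$ is Hermitian, we may also suppose that reversing all the words conjugates $a_m$.

For nonempty words $u$ of length at most $n$, let $\eta_u$ be centered complex Gaussians with $\overline{\eta_u}=\eta_{u^*}$ and $\E\eta_u\eta_v=1_{\{u=v^*\}}$. They are the image of a real standard Gaussian vector under a unitary matrix. Let $\xi_u$ be $|u|^{-1/2}$ times the sum of $\eta$ over the $|u|$ rotations of $u$. Then
\begin{equation}\label{xi}
\E\xi_u\xi_v=\text{the number of rotations that carry $u$ to $v^*$}\ .
\end{equation}
For $j\ge0$, define the random tensors
$$F^{(j)}(v_1,\dots,v_j;w)=\sum_m\frac1{m!}\sum_{u_1,\dots,u_m}a_{j+m}(v_1,\dots,v_j,u_1,\dots,u_m;w)\;{:}\xi_{u_1}\cdots\xi_{u_m}{:}\ .$$
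Put $F=F^{(0)}$. This is a Gaussian polynomial of degree at most $n$, with values in the $\ell^2$ space of words, and $\overline{F(w)}=F(w^*)$. By the rotation invariance of $a_m$, each $\xi_u$ above may be replaced by $|u|^{1/2}\eta_u$. The $j$-th derivative of $F$ in the variables $\eta$ is therefore $(|v_1|\cdots|v_j|)^{1/2}F^{(j)}(v_1,\dots,v_j;w)$. Hence the $\ell^2$ norm of $F^{(j)}$ satisfies
\begin{equation}\label{Fj}
|F^{(j)}|\le|\nabla^jF|\ .
\end{equation}

\medskip
{\bf The expansion.} Let $I_1=\E\tr W^4$ and $I_2=\E(\tr W^2)^2$. Insert (\ref{expand}) for each of the four factors $W$. Each term of $I_r$ is $N^{-r}$ times the expectation of a product of traces. These are the traces of the words $u$, which we call \emph{loops}, and of $r$ further words, which we call \emph{roots}. The root is $w_1w_2w_3w_4$ for $r=1$, and the roots are $w_1w_2$ and $w_3w_4$ for $r=2$.

By Wick's theorem, such a term is a sum over pairings $\pi$ of the positions in the words. Paired positions must carry the same letter, and must belong to \emph{different} factors $W$. Let $\gamma$ send each position to its cyclic successor in its trace. The cycles of $\gamma\pi$ are called \emph{faces}, and an empty root counts as one face. If there are $e(\pi)$ pairs and $f(\pi)$ faces, the weight of $\pi$ is $N^{-k}$, where the \emph{cost} $k$ is
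$$k=e(\pi)+r-f(\pi)\ .$$

The pairing defines a ribbon graph whose vertices are the loops and roots. By Euler's formula, a connected component of genus $\kappa$, with $j$ loops and $\rho$ roots, contributes $2\kappa+j+2\rho-2$ to the cost. A component with no root has $j\ge2$, since a loop lies within one factor. Call a component a \emph{cylinder} if $\rho=0$, $j=2$ and $\kappa=0$. Cylinders cost nothing, and in every other component $j$ is at most three times the contribution to the cost.

The number of cylinders on two loops $u$ and $v$ from different factors is (\ref{xi}). So, by Wick's theorem for the variables $\xi$, we can sum over all the cylinders, keeping the rest of the pairing fixed. By the symmetry of $a_m$, the result is
\begin{equation}\label{shapes}
I_r=\sum_{\rm shapes}\frac{N^{-k}}{j_1!\,j_2!\,j_3!\,j_4!}\;\E\sum_{\rm letters}\ \prod_{i=1}^4F^{(j_i)}(v^i_1,\dots,v^i_{j_i};w_i)\ .
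\end{equation}
A \emph{shape} consists of the numbers $j_i$ of remaining loops in each factor, the lengths of all the words, and a pairing of their positions that has no cylinder and no pair within a factor. The lengths in each factor add up to at most $n$. The inner sum assigns a letter to each pair. For a shape of cost $k$, we have $j_1+\dots+j_4\le3k$.

In the inner sum, each letter occurs in exactly two of the four tensors. Repeated use of the Schwarz inequality bounds this sum by $\prod_i|F^{(j_i)}|$. By (\ref{Fj}), H\"older's inequality and (\ref{BM}), a shape of cost $k$ thus contributes to (\ref{shapes}) at most
\begin{equation}\label{oneshape}
C\,n^{3k}N^{-k}\,\E|F|^4
\end{equation}
in absolute value.

\medskip
{\bf Counting shapes.} There are at most $(3k+1)^4(n+1)^{3k+4}$ choices of the $j_i$ and the lengths for a shape of cost $k$. Fix one, and let $\mathcal B$ be the set of positions that lie in faces of length different from $2$.

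A face of length $1$ arises from two adjacent positions that are paired. These belong to different factors, so there are at most four such faces. Allowing also for two empty roots, we get
$$f(\pi)\le\tfrac12\big(2e(\pi)-|\mathcal B|\big)+\tfrac13|\mathcal B|+6\ ,\qquad\text{and hence}\qquad|\mathcal B|\le6k+30\ .$$
If $x\notin\mathcal B$, then $(\gamma\pi)^2x=x$, which says that $\pi(\gamma^{-1}x)=\gamma(\pi x)$. Record the value of $\pi$ on $\gamma^{-1}\mathcal B$, and at one position of each nonempty trace. Going backwards around each trace, and using this rule at the unrecorded positions, we recover all of $\pi$. The record consists of at most $9k+32$ pairs of positions, so there are at most $(16n^2+1)^{9k+32}$ pairings of cost $k$.

Together with (\ref{oneshape}), this gives a universal $b_0$ such that the shapes of cost $k$ contribute to $I_r$, in total, at most
\begin{equation}\label{total}
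(2n)^{b_0(k+1)}N^{-k}\,\E|F|^4
\end{equation}
in absolute value.

\medskip
{\bf Conclusion.} Suppose first that $N\ge3(2n)^{2b_0}$. The sum of (\ref{total}) over $k\ge1$ is then at most $\frac12\E|F|^4$. In particular,
$$I_1\le2(2n)^{b_0}\,\E|F|^4\ .$$
For $r=2$, a shape of cost zero has no loops, and each of its two roots is paired with itself in a planar way. Since no pair lies within a factor, these pairings are nested, which forces $w_2=w_1^*$ and $w_4=w_3^*$. The shapes of cost zero therefore add up to exactly
$$\E\Big(\sum_wF(w)F(w^*)\Big)^2=\E|F|^4\ .$$
Hence $I_2\ge\frac12\E|F|^4$, and so $I_1\le4(2n)^{b_0}I_2$.

If instead $N<3(2n)^{2b_0}$, the elementary bound $\tr W^4\le N(\tr W^2)^2$ gives $I_1\le3(2n)^{2b_0}I_2$. In both cases we have (\ref{polyeq}). \qed

\end{document}
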